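\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\def\F{\mathbb{F}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\e{\epsilon}
\def\d{\delta}
\def\cY{\mathcal{Y}}
\def\cB{\mathcal{B}}
\def\cL{\mathcal{L}}
\def\cW{\mathcal{W}}
\def\bT{\mathbf{T}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\col}{col}

\title{A regularity lemma for rank-one differences of symmetric matrices over $\F_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be an odd prime. We show that for every bounded function on the symmetric $n\times n$ matrices over $\F_p$, almost all of the space can be partitioned into quadratic subspaces of any large fixed dimension, on each of which the function is quasirandom with respect to the differences $ww^T$. Thus, in this model of the quadratic density Hales--Jewett problem, every obstruction to uniformity for pairs gives a density increment. The main step is that any $\ell^2$-bounded combination of characters of bounded rank, however many there are, is almost constant on the cells of such a partition.
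\end{abstract}

\tableofcontents

\section{Introduction}

Gowers and Karam \cite{GK} proved the following extension to restricted alphabets of the equidistribution theorem of Green and Tao. Here and below $e(t)=\exp(2\pi it/p)$.

\begin{theorem}\label{GKthm}
Let $p$ be a prime, let $d<p$, let $S$ be a non-empty subset of $\F_p$ and let $\e>0$. If a polynomial $Q:\F_p^n\to\F_p$ of degree $d$ satisfies $|\E_{w\in S^n}e(Q(w))|\ge\e$, then it agrees on $S^n$ with a polynomial whose rank is bounded in terms of $p,d,S$ and $\e$.
\end{theorem}

They were led to it by problems of density Hales--Jewett type. The central one is Bergelson's conjecture \cite{B} that the polynomial Hales--Jewett theorem of Bergelson and Leibman \cite{BL} has a density version. The Polymath proof \cite{Pol} of the linear case suggests a plan in two steps: describe the sets that do not have the expected number of lines, and then convert that description into a density increment on a subspace. Results like Theorem \ref{GKthm} serve the first step, since they say that the relevant frequencies have low rank. The difficulty in the second step is that a set may involve an unbounded number of these frequencies.

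In this paper we carry out the second step for quadratic differences over $\F_p$, where $p$ is an odd prime that is fixed from now on. We do not prove Bergelson's conjecture. In particular, our argument does not cover characteristic 2, higher degrees, or patterns with three or more points.

Let $V=\F_p^n$ and let $S_n$ be the space of symmetric $n\times n$ matrices over $\F_p$. We regard $V^t$ as the space of $n\times t$ matrices, and write $u\cdot v=\tr(u^Tv)$. The characters of $S_n$ are the functions $\chi_Q(x)=e(Q\cdot x)$ with $Q\in S_n$. For $f=\sum_Q\hat f(Q)\chi_Q$, let $f^{=r}$ be the sum of the terms with $\rk Q=r$. We say that $f$ has \emph{level at most $r$} if $f^{=j}=0$ for all $j>r$, and \emph{pure level $r$} if $f=f^{=r}$. Norms and inner products of functions on $S_n$ refer to the uniform probability measure. Put
\[Pf(x)=\E_{w\in V}f(x+ww^T),\qquad Rf(x)=\E_{u,v\in V}f(x+uv^T+vu^T).\]
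Then $R\chi_Q=p^{-\rk Q}\chi_Q$ and $P\chi_Q=\pm\zeta^{\rk Q}\chi_Q$, where $\zeta=\E_te(t^2)$ has modulus $p^{-1/2}$ and the sign is the quadratic character of the discriminant of $Q$.

\begin{definition}
A function $f:S_n\to\C$ is \emph{$\e$-uniform} if
\begin{equation}\label{unif}
\|Pf-\E f\|_2^2=\sum_{Q\ne0}p^{-\rk Q}|\hat f(Q)|^2\le\e^2.
\end{equation}
A \emph{tile} of dimension $m$ is a set $T=\{x+\iota s\iota^T:s\in S_m\}$, where $x\in S_n$ and $\iota\in V^m$ has rank $m$. Its \emph{direction} is the column space $W$ of $\iota$. We write $f_T(s)=f(x+\iota s\iota^T)$.
\end{definition}

If $f$ is $\e$-uniform, then $\E_{x,w}g(x)f(x+ww^T)$ is within $\e\|g\|_2$ of $\E g\,\E f$ for every $g$. Tiles are the quadratic subspaces of the problem: a difference $ww^T$ in $S_m$ becomes the difference $(\iota w)(\iota w)^T$ in $S_n$. Passing from $f$ to $f_T$ does not increase the level.

Our main theorem is the following.

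\begin{theorem}\label{main}
For every $\e>0$ there is $m_0$ such that the following holds whenever $m\ge m_0$ and $n$ is large enough in terms of $m$ and $\e$. For every $f:S_n\to[-1,1]$ there are disjoint tiles of dimension $m$, covering all but a proportion $\e$ of $S_n$, such that $f_T$ is $\e$-uniform for each of these tiles $T$.
\end{theorem}

We prove it together with a stronger conclusion for functions of bounded level.

\begin{theorem}\label{tiling}
Let $r,m\ge1$ and $\e>0$, and let $n$ be large enough in terms of these. If $g:S_n\to\C$ has level at most $r$ and $\|g\|_2\le1$, then there are disjoint tiles of dimension $m$, covering all but a proportion $\e$ of $S_n$, on each of which $g$ varies by at most $\e$.
\end{theorem}

\begin{corollary}\label{increment}
Let $\eta>0$, let $m\ge1$ and let $n$ be large enough in terms of these. If $f:S_n\to[-1,1]$ is not $\eta$-uniform, then some tile $T$ of dimension $m$ satisfies $\E f_T\ge\E f+\eta^2/4$.
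\end{corollary}

The point of the corollary is that the increment does not depend on $m$, so that it can be iterated. Applying Theorem \ref{main} to an indicator function and counting inside one dense tile shows in particular that a dense subset of $S_n$ contains a pair $x,x+ww^T$ with $w\ne0$. That is the analogue in odd characteristic of the question of Gowers \cite{G} and Alon \cite{A} about graphs that differ by a clique. The theorem says more: inside almost every cell, the set has the expected number of such pairs with \emph{every} other set.

Theorem \ref{main} resembles Green's arithmetic regularity lemma \cite{Gr}, in which the cells are the cosets of one subgroup. Three examples show why the proof has to be quite different.

The first is the Gauss sum $G(x)=p^{-n/2}\sum_{l\in V}e(l^Txl)$, which has level 1. On the invertible matrices it is a constant of modulus 1 times the quadratic character of $\det x$. If we average it over the tiles with a fixed direction $W$ of dimension $m$, then only the terms with $l\perp W$ survive, and the result has norm $O(p^{-m/2})$. So no single direction can work in Theorem \ref{tiling}, nor in Theorem \ref{main} for the quadratic character of $\det x$. The direction must vary from cell to cell.

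The second is the same sum with random signs. It behaves like a Gaussian process, and is almost constant only on very rare tiles.

The third is the set of $x$ such that $xl\ne y_l$ for every $l\ne0$, where the $y_l$ are random vectors. It is a dense set defined by about $p^n$ conditions, and the number of violated conditions is approximately Poisson. A tile inside it must avoid all the violations at once.

We shall show that, apart from products of functions of lower level, these are essentially the only phenomena, and we shall construct tiles for each.

The role of Theorem \ref{tiling} is played in the linear case by the partition of insensitive sets into subspaces \cite{Pol}; see \cite{HKT} for a short recent treatment. In the polynomial case, Gowers and Karam \cite{GK2} approximated sets defined by many polynomial conditions of bounded dimension by sets of bounded complexity, and de Rancourt, Dodos and Tyros \cite{RDT} proved uniformity properties of extremal graph-codes. The fact that $P$ is far from a projection is the phenomenon found by Bergelson, Furstenberg and McCutcheon \cite{BFM} for infinitely generated groups.

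Several of our tools come from elsewhere. Sets of the form $\{x:xl=y\}$ are versions of the zooms of Khot, Minzer and Safra \cite{KMS}, which also govern hypercontractivity on spaces of matrices \cite{EKL}. The idea that small contractions force Gaussian behaviour goes back to Nualart and Peccati \cite{NP}. The moments of Gauss sums are closely related to the work of Gross, Nezami and Walter \cite{GNW}, and Lemma \ref{stab} is the odd-characteristic form of the inverse theorem for stabilizer states in \cite{AD,ABD,MT}.

\subsection{Background results}

The \emph{additive energy} of a set is the number of solutions of $a+b=c+d$ in it. Our first black box combines the Balog--Szemer\'edi--Gowers theorem with Ruzsa's version of Freiman's theorem (see \cite{TV,Ru}).

\begin{theorem}\label{BSG}
For every $c>0$ there is $C$ such that if $X\subset\F_p^N$ has additive energy at least $c|X|^3$, then some affine subspace of size at most $C|X|$ contains at least $|X|/C$ points of $X$.
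\end{theorem}

The second is Kahn's form \cite{Ka} of the Frankl--R\"odl--Pippenger theorem. We use it only to make the tiles disjoint.

\begin{theorem}\label{Kahn}
For every $k$ and $\e>0$ there is $\alpha>0$ with the following property. Suppose that the edges of a $k$-uniform hypergraph have non-negative weights, with total at most $1$ through each vertex and at most $\alpha$ through each pair of vertices. Then there is a matching whose size is at least $1-\e$ times the total weight.
\end{theorem}

We also use some standard facts about Weyl operators (see \cite{GNW}). Let $X=\F_p^N$, with counting measure. For $z=(h,\xi)\in X^2$ let $\cW_za(u)=a(u+h)e(\xi\cdot u)$, and let $[z,z']=h\cdot\xi'-h'\cdot\xi$. The $\cW_z$ form an orthogonal basis of the operators on $\ell^2(X)$, so
\begin{equation}\label{HS}
\|A\|_{HS}^2=|X|^{-1}\sum_z|\tr(\cW_zA)|^2.
\end{equation}
If the form $[\cdot,\cdot]$ is non-degenerate on a subspace $\Sigma$, then the $\cW_z$ with $z\in\Sigma$ span a full matrix algebra of degree $|\Sigma|^{1/2}$. If $\Sigma$ is Lagrangian, then they span the diagonal operators for some orthonormal basis. Put
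\[\Delta_a(z)=|\langle\cW_za,a\rangle|^2,\qquad\Theta(a)=|X|^{-1}\sum_z\Delta_a(z)^2.\]
Then
\begin{equation}\label{selfdual}
\sum_z\Delta_a(z)e([z,z'])=|X|\Delta_a(z').
\end{equation}
The quantity $\Theta(a)$ is Lipschitz on bounded subsets of $\ell^2(X)$, and is unchanged if $a$ is multiplied by a quadratic phase.

\medskip
In Section \ref{s2} we introduce fractional tilings, and the functions on which they give no increment, which we call inert. In Section \ref{s3} we construct tilings for linear families of conditions $xl=y$, and in Section \ref{s4} for arbitrary families of bounded total density. In Section \ref{s5} we use these to prove a central limit theorem for inert functions. In Section \ref{s6} we construct tilings for Gaussian functions and finish the proofs.

\section{Tilings and inert functions}\label{s2}

It is convenient to work with sequences. Unless stated otherwise, all objects depend on a suppressed index, $n\to\infty$, and limits are taken along a fixed non-principal ultrafilter. An assertion about a sequence is required to hold for a set of indices in the ultrafilter. Parameters such as $m,r,t,\e$ are fixed. A quantity is \emph{non-negligible} if it is not $o(1)$.

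We use two principles without comment. An estimate that holds for every sequence of choices holds uniformly in the choice. A statement that holds for every fixed $\tau>0$ also holds for some $\tau\to0$.

\begin{definition}
An \emph{$m$-tiling with error $\e$} is a random tile $T$ of dimension $m$ such that a uniformly random point of $T$ is within total variation distance $\e$ of the uniform distribution on $S_n$. A sequence of functions $g$ is \emph{tileable} if for all $m$ and $\e>0$ there is an $m$-tiling with error $\e$ such that, with probability at least $1-\e$, $g$ varies by at most $\e$ on $T$.
\end{definition}

A tile with direction $W$ splits exactly into tiles with any direction $W'\subset W$. More generally we may \emph{refine} a tiling by replacing each $T$ by a tiling of $T$, and the errors add. If $k\ge0$ is a function on $S_n$, then for an $M$-tiling with error $\d$,
\begin{equation}\label{markov}
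\P[\E k_T>K]\le K^{-1}\E k+\d|S_M|,
\end{equation}
by Markov's inequality applied to $\min(k,K|S_M|)$. Before refining a tiling we always take its dimension to be large and its error to be small in terms of its dimension. Bounds on $L^1$ and $L^2$ norms are then inherited by most tiles.

Our tilings will come from weights. From now on $\iota$ is uniformly distributed on $V^m$, so that it has rank $m$ with probability $1-o(1)$, and $W$ is its column space. Call a bounded function $\lambda(x,\iota)\ge0$ \emph{invariant} if $\lambda(x+\iota s\iota^T,\iota)=\lambda(x,\iota)$ for all $s\in S_m$. If we choose $(x,\iota)$ with probability proportional to such a $\lambda$, then a random point of the corresponding tile has density proportional to $\E_\iota\lambda(\cdot,\iota)$.

Let $\bT(r)$ be the statement that every $L^2$-bounded sequence of functions of level at most $r$ is tileable. It is trivial for $r=0$, and we shall prove it by induction.

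\begin{lemma}\label{reduce}
Assume $\bT(r-1)$, and let $h$ be bounded in $L^2$. Suppose that for all $M$ and $\d>0$ there is an $M$-tiling with error $\d$ such that, with probability at least $1-\d$, $h_T$ is uniformly within $\d$ of a function of level at most $r-1$. Then $h$ is tileable. This applies in particular if $h=\Phi^{=r}$ for a tileable $\Phi$ of level at most $r$.
\end{lemma}

\begin{proof}
By \eqref{markov}, the approximating function has bounded $L^2$ norm on most tiles, so we can refine these tiles using $\bT(r-1)$. For the last statement, note that $\Phi-\Phi^{=r}$ has level at most $r-1$.
\end{proof}

Let $F$ be a sequence of functions from $S_n$ to the unit ball of a Hilbert space. The \emph{energy} of a tiling is $\E_T\|\E F_T\|^2$. Let $\mathcal E(m,\e)$ be the limit of the supremum of the energies of the $m$-tilings with error $\e$. By splitting and convexity, it does not increase when $m$ increases or $\e$ decreases, and it is at least $\lim\|\E F\|^2$.

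\begin{definition}
The sequence $F$ is \emph{inert} if $\inf_{m,\e}\mathcal E(m,\e)=\lim\|\E F\|^2$.
\end{definition}

\begin{lemma}\label{orth}
If $f:S_n\to[-1,1]$ is inert, and $h$ is tileable and bounded in $L^2$, then $\langle f-\E f,h\rangle=o(1)$.
\end{lemma}

\begin{proof}
Truncating $h$ at height $K$ preserves tileability and changes $h$ by $O(1/K)$ in $L^1$, so we may assume that $h$ is bounded. For an $m$-tiling with error $\e$ that witnesses its tileability, the inner product is $\E_T(\E f_T-\E f)\overline{\E h_T}+O(\e)$. Also $\E_T|\E f_T-\E f|^2\le\mathcal E(m,\e)-|\E f|^2+O(\e)$, which can be made arbitrarily small.
\end{proof}

The next lemma replaces the usual energy increment iteration.

\begin{lemma}\label{exhaust}
For every $F$ as above there is a sequence of $M$-tilings, with $M\to\infty$ and error $o(|S_M|^{-1})$, such that every event of non-negligible probability contains a sequence of tiles $T$ for which $F_T$ is inert.
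\end{lemma}

\begin{proof}
Let $\mathcal E_\infty=\inf\mathcal E(m,\e)$. By diagonalization there are tilings with dimension and error as stated and with energy at least $\mathcal E_\infty-o(1)$. Consider an event of probability at least $\eta$, and choose $m_j,\e_j$ with $\mathcal E(m_j,2\e_j)\le\mathcal E_\infty+\eta8^{-j}$. Let $\d_j(T)\ge0$ be the amount by which the supremum of the energies of the $m_j$-tilings of $T$ with error $\e_j$ exceeds $\|\E F_T\|^2$. Refinement shows that $\E\d_j\le\eta8^{-j}+o(1)$. Hence, for some $J\to\infty$, we have $\P[\d_j>2^{-j}]\le2\eta4^{-j}$ for all $1\le j\le J$. These bounds sum to less than $\eta$, so the event contains a tile with $\d_j\le2^{-j}$ for all $j\le J$.
\end{proof}

\section{Linear families of conditions}\label{s3}

A \emph{label} is a pair $z=(l,y)\in V^t\times V^t$, which we think of as the condition $xl=y$. Put $D_xz=y-xl$. Given a linear space $\Sigma$ of labels and a tile $T$ through $x$ with direction $W$, let
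\[\Sigma_T=\{z\in\Sigma:D_xz\in W^t\}.\]
This does not depend on the choice of $x\in T$. We call $T$ \emph{$\Sigma$-closed} if $l\perp W$ for every $(l,y)\in\Sigma_T$, meaning that every column of $l$ is orthogonal to $W$. In that case each condition in $\Sigma$ holds either everywhere or nowhere on $T$.

\begin{proposition}\label{pencil}
Suppose that $\dim\Sigma=tn+O(1)$, and that for some constant $C$ the set of $x$ with $\dim\ker(D_x|_\Sigma)\le C$ has non-negligible density. Then for all $m$ and $\e>0$ there is an $m$-tiling with error $\e$ all of whose tiles are $\Sigma$-closed.
\end{proposition}

\begin{proof}
We first find closed tiles of large dimension $M$ that cover points with a density bounded independently of $M$. We then flatten this density by a random translation of bounded rank.

\medskip\noindent\textbf{Step 1.} Let $E$ be the set of $(x,\iota)\in S_n\times V^M$ such that the tile is $\Sigma$-closed, $W^t\subset D_x\Sigma$, and $\dim\ker(D_x|_\Sigma)\le C$. On a closed tile the restriction of $D_x$ to $\Sigma_T$ does not depend on $x$, so $1_E$ is invariant. Let $\theta_M(x)=\P_\iota[(x,\iota)\in E]$.

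Fix $x$ satisfying the kernel bound. Then $D_x\Sigma$ has bounded codimension. Choose a linear map $\phi:V^t\to V^t$ such that each $v\in D_x\Sigma$ is the image of a label in $\Sigma$ with first component $\phi(v)$. Membership of $E$ means that $W^t\subset D_x\Sigma$, that $l\perp W$ for all $(l,y)$ in the kernel, and that $\phi(v)\perp W$ for all $v\in W^t$. The first two requirements are boundedly many linear conditions on $W$, and a linear form vanishes on $W$ if and only if its tensor square vanishes on $W\times W$. Thus there are spaces $\cB_x^+$ and $\cB_x^-$ of symmetric and antisymmetric bilinear forms, of total dimension at most a constant $k$, such that $(x,\iota)\in E$ if and only if all these forms vanish on $W\times W$.

As $x$ varies, the ranks of these forms have a limiting distribution on $\{0,1,\dots,\infty\}$. Choose a threshold tending to infinity so slowly that the ranks below it are tight, and call the forms with those ranks \emph{small}. Outside a set of $x$ of density $o(1)$, the small forms make up subspaces of $\cB_x^\pm$, say of codimensions $a^\pm$. Let $V_0$ be their common kernel and let $\rho=\dim V/V_0$, which is tight. The \emph{type} of $x$ consists of $a^+$, $a^-$ and the isomorphism class of the system of small forms on $V/V_0$. There are finitely many types for each $\rho$.

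Choose bases for complements of the small forms. Any non-trivial linear combination of the upper-triangular entries of their restrictions to $W$, omitting the diagonal for antisymmetric forms, is a quadratic form in $\iota$ of rank tending to infinity. So these entries are asymptotically uniform, even after conditioning on $\iota$ modulo $V_0$. With $a=a^++a^-$, it follows that outside a set of density $o(1)$,
\begin{equation}\label{theta}
\theta_M(x)=p^{-a\binom M2-a^+M}\,\omega_M+o(1).
\end{equation}
Here $\omega_M$ is the probability that the small forms vanish on $W\times W$. It depends only on the type, and is at least $p^{-\rho M}$.

Suppose that some small form $B$ has rank at least $2b$. The probability that the forms $B(w_i,\cdot)$, for the first $\lfloor M/2\rfloor$ columns $w_i$ of $\iota$, span a space of dimension less than $b$ is at most $p^{4b^2-b\lfloor M/2\rfloor}$. Otherwise each remaining column must satisfy $b$ independent linear conditions. Hence
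\begin{equation}\label{tail}
\omega_M\le2p^{4b^2-b\lfloor M/2\rfloor}\quad\text{whenever }\rho\ge2bk.
\end{equation}

Among the types of non-negligible density choose one with $a$ minimal, say with parameters $a_0,\rho_0$. Then $\E\theta_M\ge cp^{-a_0\binom M2-(k+\rho_0)M}$, where $c>0$ is independent of $M$. Take $b=2(k+\rho_0)+2$. By \eqref{theta} and \eqref{tail}, the types with $a>a_0$, and those with $a=a_0$ and $\rho\ge2bk$, carry a proportion of $\E\theta_M$ that tends to $0$ as $M\to\infty$. For fixed $M$, the types of negligible density carry $o(1)$. There remain finitely many types of non-negligible density, and on each of them $\theta_M$ is constant up to $o(1)$. Therefore, for large $M$,
\[\theta_M/\E\theta_M=h_1+h_2,\qquad0\le h_1\le C_1,\qquad\|h_2\|_1\le\e/4,\]
where $C_1$ is independent of $M$.

\medskip\noindent\textbf{Step 2.} Choose $j$ with $p^{-j}C_1\le\e/4$, and take $M\ge m+2jt^2$ large. Pick $(x,\iota)$ uniformly from $E$, with $\iota$ of rank $M$, and translate its tile $T$ by $s_0=\sum_{i\le j}(u_iv_i^T+v_iu_i^T)$, where the $u_i,v_i$ are independent and uniform. A random point of $T+s_0$ has density $R^j(h_1+h_2)$, up to $o(1)$. Since $R$ has norm $1/p$ on functions of mean zero, we have an $M$-tiling with error $\e$.

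Let $U$ be the span of the $u_i$ and $v_i$. Every label in $\Sigma_{T+s_0}$ satisfies $D_xz\in(W+U)^t$, and $\Sigma_T$ has codimension at most $2jt$ in the space of such labels of $\Sigma$. As $T$ is closed, there is a subspace $W'\subset W$ of codimension at most $2jt^2$ such that $l\perp W'$ for all $(l,y)\in\Sigma_{T+s_0}$. Splitting $T+s_0$ along an $m$-dimensional subspace of $W'$ gives closed tiles.
\end{proof}

\section{Arbitrary families of conditions}\label{s4}

A \emph{zoom with $t$ equations} is a non-empty set $\{x:xl=y\}$, where $l\in V^t$ has independent columns. For such $l$,
\begin{equation}\label{density}
\mu(l,y):=\P_x[xl=y]=p^{-tn+\binom t2}\,1[l^Ty\text{ is symmetric}].
\end{equation}
The \emph{mass} of a family of zooms is the sum of their densities, and repetitions are allowed. A zoom \emph{cuts} a tile if it meets the tile without containing it. A zoom that meets a tile contains it if and only if $l\perp W$. In general the intersection is a zoom in $S_m$ with $\rk(\iota^Tl)$ equations.

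Call a sequence of families of zooms \emph{tileable} if for all $m$ and $\e>0$ there is an $m$-tiling with error $\e$ such that, with probability at least $1-\e$, no member of the family cuts $T$. The aim of this section is to show that bounded mass is enough for this.

Fix a basis for each $t$-dimensional subspace of $V$. A family of distinct zooms with $t$ equations then becomes a set $\cY$ of labels, in which distinct values of $l$ have distinct spans. Let $Y_l=\{y:(l,y)\in\cY\}$. A \emph{projection of rank $i$} is a map $(l,y)\mapsto(l\pi,y\pi)$, where $\pi$ is a $t\times i$ matrix of rank $i$. We begin with the families that have no structure.

\begin{lemma}\label{poisson}
Let $t\ge1$ and $|\cY|=O(p^{tn})$. Suppose that, for some $\tau=o(1)$,
\begin{enumerate}
\item[(i)] every fibre on $\cY$ of a projection of rank $i$, where $0<i<t$, has size at most $\tau p^{(t-i)n}$;
\item[(ii)] $|Y_l|\le\tau p^{tn}$ for every $l$;
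\item[(iii)] $\cY$ has additive energy $o(p^{3tn})$.
\end{enumerate}
Then $\cY$ is tileable.
\end{lemma}

\begin{proof}
For a set $S\subset V^t$ of bounded size that contains $0$, put
\[\cL_S(x)=\{l:xl\in Y_l+S\},\qquad\Lambda_S=\E_x|\cL_S(x)|=O(1).\]
We omit the subscript when $S=\{0\}$. The main claim is that for each $k$,
\begin{equation}\label{palm}
\sum_{|L|=k}\Big|\P_x[\cL(x)=\cL_S(x)=L]-e^{-\Lambda_S}\,\P_x[L\subset\cL(x)]\Big|=o(1).
\end{equation}
The set $\cY^+=\cY+(\{0\}\times S)$ still satisfies (i)--(iii), with $\tau$ multiplied by a constant. Call a tuple of labels in $\cY^+$ \emph{independent} if all the columns of all its first components are linearly independent.

\medskip\noindent\textbf{Dependent tuples.} We show that the expected number of dependent tuples of a given length, with distinct first components, all of whose conditions hold at $x$ is $o(1)$.

Reveal the labels one at a time. Suppose that the span of the next $l$ meets the span of the earlier ones in dimension $i$. Then a rank-$i$ projection of the label is determined up to boundedly many choices, and by \eqref{density} its condition holds with conditional probability $O(p^{-(t-i)n})$. So this step contributes a factor $O(\tau)$ if $0<i<t$, and $O(1)$ otherwise. We may therefore discard the tuples that have a step with $0<i<t$ in some ordering.

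In any other dependent tuple take a minimal dependent subtuple $z_1,\dots,z_b$. Here $b\ge3$, because the spans are distinct. Any $b-1$ of the first components form a basis for the span of all $b$, so $l_b=\sum_{j<b}l_jA_j$ with every $A_j$ invertible. If all the conditions hold, then $z_b=\sum_{j<b}z_jA_j$. By Fourier inversion and H\"older's inequality, this equation has at most $|\cY^+|^{b-3}(|\cY^+|\,\mathcal A)^{1/2}=o(p^{(b-1)tn})$ solutions, where $\mathcal A$ is the additive energy of $\cY^+$. The conditions of each solution hold with probability $O(p^{-(b-1)tn})$, which proves the assertion. Note also that by (i) and (ii) the number of dependent tuples of length $b$ is $o(p^{btn})$.

\medskip\noindent\textbf{Independent tuples.} By \eqref{density}, the conditions of an independent tuple hold with probability $\prod_j\mu(z_j)\prod_{j<j'}\kappa(z_j,z_{j'})$, where
\[\kappa(z,z')=p^{t^2}1[l^Ty'=y^Tl']=\sum_{A\in\F_p^{t\times t}}e\big(A\cdot(l^Ty'-y^Tl')\big).\]
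For functions $u,v$ on $\cY^+$ bounded by $1$ we have
\begin{equation}\label{cut}
\sum_{z,z'}u(z)v(z')(\kappa(z,z')-1)=o(p^{2tn}).
\end{equation}
Indeed, the term of a matrix $A$ of rank $i>0$ is a perfect pairing between rank-$i$ projections of $z$ and $z'$, which lie in a space of size $p^{2in}$. If $i<t$, then Parseval's identity and (i) bound its contribution by $O(p^{in}\cdot\tau p^{(t-i)n}\cdot p^{tn})$. If $i=t$, then H\"older's inequality bounds it by $|\cY^+|^{3/4}(p^{2tn}\mathcal A)^{1/4}$, and we use (iii).

Now fix $j$. For $z_1,\dots,z_k\in\cY$ consider
\[\sum_{z_1',\dots,z_j'\in\cY^+}\ \prod_a\mu(z_a')\prod_{a<b}\kappa(z_a',z_b')\prod_{a,b}\kappa(z_a',z_b).\]
This equals $\Lambda_S^j+o(1)$ in $L^2$ with respect to the weights $\prod_b\mu(z_b)$. To see this, expand the first and second moments and use \eqref{cut} to replace the factors $\kappa$ by $1$, one at a time. Write $N_L=|\cL_S(x)\setminus L|$. Together with the estimates for dependent tuples, this gives
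\[\sum_{|L|=k}\Big|\E_x1[L\subset\cL(x)]\binom{N_L}j-\frac{\Lambda_S^j}{j!}\,\P_x[L\subset\cL(x)]\Big|=o(1).\]
Since $\sum_{|L|=k}\P[L\subset\cL(x)]=O(1)$, the Bonferroni inequalities give \eqref{palm}.

\medskip\noindent\textbf{The tiling.} Fix a large $K$, let $q(x)=\P_\iota[\cL(x)\perp W]$, and set
\[\lambda(x,\iota)=1[|\cL(x)|\le K]\ 1[\cL(x)\perp W]\ 1[\cL_{W^t}(x)=\cL(x)]\ \frac{e^{\Lambda_{W^t}-\Lambda}}{q(x)}.\]
This weight is bounded. The set $\cL_{W^t}$ is constant on the tile, and so is $xl$ when $l\perp W$. Hence $\lambda$ is invariant, and no zoom cuts a tile in its support.

If $v\notin Y_l$ and $c$ is a non-zero $m\times t$ matrix, then $v+\iota c$ is uniform on a set of size $p^{n\rk c}$. By (i) or (ii), $Y_l$ has density at most $\tau$ in that set. So $\P_\iota[v\in Y_l+W^t]=o(1)$. For two independent directions $W,W'$, it follows that
\[(\Lambda_{W^t}-\Lambda)+(\Lambda_{W'^t}-\Lambda)-(\Lambda_{W^t\cup W'^t}-\Lambda),\]
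which is bounded and non-negative, has mean $o(1)$. Applying \eqref{palm} with $S=\{0\}$, $W^t$ and $W^t\cup W'^t$, we find that both the mean and the mean square of $\E_\iota\lambda(x,\iota)$ are $\P[|\cL(x)|\le K]+o(1)$. Thus $\E_\iota\lambda=1[|\cL|\le K]+o(1)$ in $L^2$, and $\lambda$ gives a tiling with error $O(1/K)$.
\end{proof}

\begin{proposition}\label{zoom}
Every sequence of families of zooms with at most $t$ equations and bounded mass is tileable.
\end{proposition}

\begin{proof}
We use induction on $t$, the case $t=0$ being trivial. Let $k(x)$ be the number of members that contain $x$. Let $F(x)=k(x)^{-1/2}\sum_{Z\ni x}e_Z$, where the $e_Z$ are orthonormal and an empty sum gives $0$. Take the tilings of Lemma \ref{exhaust}. It is enough to show that with probability $1-o(1)$ the zooms that cut $T$ cover a proportion $o(1)$ of it, since we can then split $T$ into tiles of dimension $m$. If this is false, then by \eqref{markov} and Lemma \ref{exhaust} we can restrict to a sequence of tiles on which $F$ is inert, the mass is bounded, and the proper zooms cover a non-negligible set. We rename these tiles $S_n$ and derive a contradiction.

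Discard the zooms in which less than a proportion $\gamma$ of the points satisfy $k\le K$. They cover a set of density $O(\gamma+1/K)$. So for suitable $\gamma$ and $K$ there remains a family $\cY$ of distinct zooms with non-negligible mass, all with the same positive number of equations. Every subfamily of $\cY$ of non-negligible mass covers a non-negligible part of $\{k\le K\}$.

We claim that some subfamily $\cY'$ of non-negligible mass is tileable. By induction we may assume that the number of equations is $t$.

\medskip\noindent\textbf{Case 1.} Some subfamily of non-negligible mass has an image of size $O(p^{in})$ under a projection of rank $i$, where $0<i<t$. The image is a family of zooms of bounded mass, so it is tileable by induction. On a tile that it does not cut, the members of the subfamily have at most $t-i$ equations, and on most such tiles they have bounded mass. We apply the induction hypothesis again.

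\medskip\noindent\textbf{Case 2.} Some subfamily of non-negligible mass lies in an affine subspace of size $O(p^{tn})$. Let $\Sigma$ be the linear span of that subspace, so $\dim\Sigma=tn+O(1)$. For a non-negligible set of $x$, the space $\ker(D_x|_\Sigma)$ contains a label with $l$ of rank $t$. Then at least a proportion $p^{-t}$ of its labels have this property, because some minor of $l$ is a non-zero function of degree at most $t$ on it. By \eqref{density}, the expected number of such labels is $O(1)$. So Markov's inequality gives the hypothesis of Proposition \ref{pencil}, and the subfamily is tileable.

\medskip\noindent\textbf{Case 3.} Neither case applies. For fixed $\tau$, the labels in fibres that violate Lemma \ref{poisson}(i) have negligible mass, since we are not in Case 1. Remove them, for some $\tau\to0$. As we are not in Case 2, condition (ii) holds, and so does (iii) by Theorem \ref{BSG}. Hence Lemma \ref{poisson} applies.

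\medskip
This proves the claim. Let $F'$ consist of the coordinates of $F$ that belong to $\cY'$. Each proper zoom has density $o(1)$, so $\|\E F'\|=o(1)$. On a tile contained in a member of $\cY'$ we have $\|\E F'_T\|\ge\E k_T^{-1/2}$. So the tilings for $\cY'$ with small error $\e$ have $F'$-energy at least a constant $c>0$ that is independent of $m$ and $\e$. By convexity their $(F-F')$-energy is at least $\|\E(F-F')\|^2-O(\e)$. Thus $F$ is not inert.
\end{proof}

\section{A central limit theorem for inert functions}\label{s5}

Throughout this section we assume $\bT(r-1)$, we let $f:S_n\to[-1,1]$ be inert, and we put $g=f^{=r}$. By Lemma \ref{orth},
\begin{equation}\label{perp}
\langle g,h\rangle=o(1)\quad\text{for every tileable $L^2$-bounded $h$ of pure level $r$.}
\end{equation}
We shall deduce that the translates of $g$ are asymptotically jointly Gaussian. We write $\col Q$ for the column space of $Q$.

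\begin{lemma}\label{atoms}
Uniformly in $v\ne0$, we have $\sum_{Q:\,v\in\col Q}|\hat g(Q)|^2=o(1)$. In particular, $\|\hat g\|_\infty=o(1)$.
\end{lemma}

\begin{proof}
The corresponding part of $g$ has level at most $r-1$ on every tile with $W\perp v$. Apply Lemma \ref{reduce} and \eqref{perp}.
\end{proof}

\subsection{Multiplication operators}

Split the columns of $l\in V^r$ into four possibly empty blocks $(\sigma,\alpha,\beta,\tau)$, and let $t$ be the size of the last. A \emph{pattern} is such a splitting together with an invertible $B\in S_r$ whose blocks in positions $\alpha\beta$, $\tau\alpha$, $\tau\beta$ and $\tau\tau$ vanish. We require in addition that $\sigma$ is non-empty or that $\alpha$ and $\beta$ are both non-empty. As $B$ is invertible, $B_{\sigma\tau}$ has rank $t$.

Given a pattern, a value of $\sigma$ with independent columns, a matrix $y\in V^t$, and functions $u,v$ of $\ell^2$ norm at most $1$ supported on matrices with independent columns, define the \emph{test function}
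\[\Phi=\sum_{\alpha,\beta,\tau}u(\alpha)v(\beta)e(-\tau\cdot y)\chi_{lBl^T}.\]
Summing over $\tau$ shows that $\Phi$ is supported on the set
\begin{equation}\label{support}
\{x:2x\sigma B_{\sigma\tau}=y\},
\end{equation}
which is empty or a zoom with $t$ equations. For $h$ of pure level $r$, let $N(h)$ be the maximum of $|\langle h,\Phi\rangle|$ over all test functions.

\begin{lemma}\label{operator}
Let $h,b,b'$ have pure levels $r,j,j'$. If $|j-j'|<r$, then
\[|\langle hb,b'\rangle|\le C_{r,j}N(h)\|b\|_2\|b'\|_2.\]
If $|j-j'|=r$, then the same holds with $\|h\|_2$ in place of $N(h)$.
\end{lemma}

\begin{proof}
The inner product is a sum over the triples with $Q+Q_1=Q_2$ and ranks $r,j,j'$. If $j'=j+r$, then $\col Q_2=\col Q\oplus\col Q_1$. So each $Q_2$ lies in boundedly many triples, and the Cauchy--Schwarz inequality gives the bound. The case $j'=j-r$ is symmetric.

Suppose that $|j-j'|<r$. Each of the column spaces $L,L_1,L_2$ lies in the sum of the other two. Choose a basis $\sigma$ of their intersection, and extend it by $\alpha$, $\beta$, $\gamma$ to bases of $L\cap L_1$, $L\cap L_2$, $L_1\cap L_2$. Extend $(\sigma,\alpha,\beta)$ by $\tau$ to a basis $l$ of $L$, and write $\tau=\tau_2-\tau_1$ with the columns of $\tau_i$ in $L_i$. As in the standard classification of triples of subspaces, the columns of $\sigma,\alpha,\beta,\gamma,\tau_1,\tau_2$ are independent, and $(\sigma,\alpha,\gamma,\tau_1)$ and $(\sigma,\beta,\gamma,\tau_2)$ are bases of $L_1$ and $L_2$.

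Write $Q=lBl^T$. Neither $Q_1$ nor $Q_2$ has terms in $\alpha\beta$, $\tau_2\alpha$, $\tau_1\beta$ or $\tau_1\tau_2$, so $B$ has the required zero blocks. If $\sigma$ is empty, then so is $\tau$, and $|j-j'|<r$ forces $\alpha$ and $\beta$ to be non-empty. Thus we have a pattern.

There are boundedly many $\mathrm{GL}_n$-orbits of triples. The sum over an orbit is a constant multiple of a sum over independent $\sigma,\alpha,\beta,\gamma,\tau_1,\tau_2$, with the coefficient matrices of $Q,Q_1,Q_2$ fixed. If we drop independence, then we add a bounded linear combination of sums over orbits with the same ranks and smaller $\dim(L+L_1)$. Indeed, in any non-zero term the variables still give bases of the three column spaces. So it suffices to bound the unrestricted sums.

Take the Fourier transform $\tilde a(y)=\sum_\tau a(\tau)e(\tau\cdot y)$ of each of the three coefficient functions in its last variable. The unrestricted sum becomes
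\[\sum_{\sigma,\gamma}\E_y\sum_{\alpha,\beta}\tilde h(\sigma,\alpha,\beta,y)\,\tilde b(\sigma,\alpha,\gamma,y)\,\overline{\tilde b'(\sigma,\beta,\gamma,y)}.\]
The innermost sum has modulus at most $N(h)\|\tilde b(\sigma,\cdot,\gamma,y)\|_{\ell^2}\|\tilde b'(\sigma,\cdot,\gamma,y)\|_{\ell^2}$. The Cauchy--Schwarz inequality and Parseval's identity finish the proof.
\end{proof}

\begin{lemma}\label{approx}
There is a real function $h$ of pure level $r$ with $\|g-h\|_2=o(1)$ and $N(h)=o(1)$.
\end{lemma}

\begin{proof}
Fix $\eta>0$, and let $h$ be the nearest point to $g$ in the convex set of functions of pure level $r$ with $N\le\eta$. This set is closed under conjugation, so $h$ is real. It is enough to show that $g'=g-h$ has norm $o(1)$.

For $h'$ in the convex set we have $\operatorname{Re}\langle g',h'\rangle\le\langle g',h\rangle\le1$. Taking $h'=0$ gives $\|g'\|_2^2\le\langle g,g'\rangle$. By the bipolar theorem,
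\[g'=\sum_ic_i\Phi_i^{=r},\qquad\sum_i|c_i|\le1/\eta,\]
for some test functions $\Phi_i$. We split this sum as $h_1+h_2+h_3$, using the fact that the level-$r$ part of $\sum_la(l)\chi_{lBl^T}$ has norm $O(\|a\|_{\ell^2})$.

Let $h_1$ consist of the terms with $\sigma$ empty. Such a $\Phi$ is a product of two $L^2$-bounded functions of level less than $r$, so it is tileable by two applications of $\bT(r-1)$. Also $\|\Phi^{=r}\|_2=O(1)$. By Lemma \ref{reduce} and \eqref{perp}, $\langle g,\Phi^{=r}\rangle=o(1)$ uniformly. Hence $h_1$ is bounded in $L^2$ and $\langle g,h_1\rangle=o(1)$.

Group the other terms according to the pattern, $\sigma$ and $y$. The \emph{weight} of a group is the sum of its $|c_i|$. Fix $\d>0$, and let $h_2$ consist of the groups of weight at most $\d p^{-tn}$. For a given pattern, the coefficient functions of different groups are orthogonal, and a group of weight $c$ has $\ell^2$ norm at most $cp^{tn/2}$. So $\|h_2\|_2^2=O(\d/\eta)$.

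The remainder $h_3=g'-h_1-h_2$ is therefore bounded in $L^2$. It equals $\Psi^{=r}$, where $\Psi$ is the sum of the remaining $c_i\Phi_i$. Each pattern has at most $p^{tn}/(\d\eta)$ remaining groups, so their zooms \eqref{support} have bounded mass. Apply Proposition \ref{zoom}. Most tiles are cut by none of these zooms and lie in boundedly many of them. Split each such tile along a subspace of bounded codimension that is orthogonal to the $\sigma$ of every group whose zoom contains it. On the resulting tiles each $\Phi_i$ in $\Psi$ vanishes or has level at most $r-1$. Hence $\Psi$ has level at most $r-1$ there, and so does $h_3$. By Lemma \ref{reduce} and \eqref{perp}, $\langle g,h_3\rangle=o(1)$.

Thus $\|g'\|_2^2\le O((\d/\eta)^{1/2})+o(1)$ for every $\d>0$.
\end{proof}

\subsection{Gauss sums}

The Gauss sum in the introduction has $N(G^{=1})=o(1)$, so we need one more estimate. The next lemma is known, at least for $p=2$ \cite{AD,ABD,MT}. We include a proof along the same lines for odd $p$.

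\begin{lemma}\label{stab}
If $a\in\ell^2(X)$ has norm $1$ and $\Theta(a)\ge c>0$, then there are a Lagrangian subspace of $X^2$ and a common unit eigenvector $\psi$ of its Weyl operators such that $|\langle a,\psi\rangle|$ is bounded below in terms of $c$.
\end{lemma}

\begin{proof}
Write $\Delta=\Delta_a$. Then $\Delta\le1$ and $\sum\Delta=|X|$. By \eqref{selfdual} and convexity, the additive energy of the function $\Delta$ is $|X|^2\sum\Delta^4\ge c^3|X|^3$. The part of $\Delta$ below $\gamma=c^3/16$ has energy at most $\gamma|X|^3$. The fourth root of the energy is a norm, so the set $\{\Delta\ge\gamma\}$ has energy at least $\gamma|X|^3$, while its size is at most $|X|/\gamma$. By Theorem \ref{BSG}, $\Delta$ has sum $\Omega(|X|)$ on a coset of a subspace $\Sigma$ of size $O(|X|)$. The Fourier transform of $\Delta$ is non-negative, so its sum over a coset of any subspace is at most its sum over that subspace.

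Write $\Sigma=\Sigma_0\oplus\Sigma'$, where $\Sigma_0$ is the radical. Let $A=\sum_{z\in\Sigma'}\overline{\langle\cW_za,a\rangle}\,\cW_z$ and $s=\sum_{\Sigma'}\Delta$. As $A$ lies in a matrix algebra of degree $|\Sigma'|^{1/2}$, we have $s^2=\langle Aa,a\rangle^2\le\|A\|^2\le|\Sigma'|^{1/2}s$. Hence $\sum_\Sigma\Delta\le|\Sigma_0|s\le|\Sigma||\Sigma'|^{-1/2}$, so $|\Sigma'|=O(1)$. It follows that $\Delta$ has sum $\Omega(|X|)$ on $\Sigma_0$, and therefore on a Lagrangian subspace containing $\Sigma_0$. That sum is $|X|\sum_\psi|\langle a,\psi\rangle|^4$, where $\psi$ runs over the corresponding orthonormal basis. Since $\sum_\psi|\langle a,\psi\rangle|^2=1$, the result follows.
\end{proof}

\begin{lemma}\label{nogauss}
Let $B\in S_r$ be invertible, and let $a(l)=\hat g(lBl^T)$ for $l\in X=V^r$. Then $\Theta(a)=o(1)$.
\end{lemma}

\begin{proof}
Suppose not. Since $\|a\|_{\ell^2}=O(1)$, Lemma \ref{stab} gives a unit vector $\psi$ with $\langle a,\psi\rangle$ non-negligible. Write the elements of its Lagrangian subspace as $(h,2yB)$. The labels $(h,y)$ form a space $\Sigma$ of dimension $rn$. Put
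\[\phi_x(v)=\sum_l\psi(l)\chi_{lBl^T}(x)e(l\cdot v),\qquad G(x)=\phi_x(0),\]
and define $\phi^a_x$ in the same way with $a$ in place of $\psi$. Substituting $l+h$ for $l$ shows that for each $z=(h,y)\in\Sigma$,
\begin{equation}\label{eigen}
\phi_x\big(v+2(D_xz)B\big)=c_{x,z}\,e(h\cdot v)\,\phi_x(v),\qquad|c_{x,z}|=1.
\end{equation}
Let $H_x$ be the space of first components of $\ker(D_x|_\Sigma)$, which has the same dimension as that kernel. By \eqref{eigen}, $\phi_x$ is supported on a coset of $H_x^\perp$. The pairs $(h,2(D_xz)B)$ again form a Lagrangian subspace, so their second components fill $H_x^\perp$.

We check the hypothesis of Proposition \ref{pencil}. Projection to level $r$ can be approximated in operator norm by polynomials in $R$, which are bounded on $L^\infty$. So $|g|^2$ is uniformly integrable. The same is true of $|\phi_x^a(v)|^2$ as a function of $(x,v)$, for the following reason.

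For large fixed $k$, choose $U\in V^k$ such that almost all of the $\ell^2$ mass of $a$ lies on those $l$ for which $U^Tl$ has rank $r$. A random $U$ will do. The other terms contribute little to $\phi^a$ in $L^2$. Now consider the terms with $U^Tl=u$, for a given $u$ of rank $r$, and choose $u'$ with $u'u=I$. For these terms $e(l\cdot v)=\chi_{lBl^T}(s_v)$, where $s_v$ is the symmetric part of $vB^{-1}u'U^T$. Their sum is thus the value at $x+s_v$ of the part of $g$ with $U^TQU=uBu^T$. That part is a bounded linear combination of boundedly many translates of $g$, and there are boundedly many $u$.

For every $x$ we have $\langle a,\psi\rangle=\E_v\phi_x^a(v)\overline{\phi_x(v)}$, where $\phi_x$ has $L^2$ norm $1$ and support of density at most $1/|H_x|$. By uniform integrability, $|H_x|$ must be bounded on a non-negligible set of $x$. So Proposition \ref{pencil} applies.

On a $\Sigma$-closed tile we have $W^r\subset H_x^\perp$. Every element of $W^r$ is therefore of the form $2(D_xz)B$, and the corresponding $h$ is orthogonal to $W$. By \eqref{eigen}, $\phi_x$ restricts to a multiple of a character on $W^r$. Taking the inverse Fourier transform, we see that $\sum_{l:\,\iota^Tl=u}\psi(l)\chi_{lBl^T}(x)$ is non-zero for at most one $u$. So $G_T$ is a multiple of the single character $\chi_{uBu^T}$, and it becomes constant after splitting along the kernel of $u^T$.

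Hence $G$ is tileable, and by Lemma \ref{reduce} so is the $L^2$-bounded function $G^{=r}$. But $\langle g,G^{=r}\rangle=\langle a,\psi\rangle$, which contradicts \eqref{perp}.
\end{proof}

\subsection{Moments}

\begin{proposition}\label{clt}
If $Z$ is a linear combination of boundedly many translates of $g$, with bounded real coefficients, then $\E\exp(iZ)=\exp(-\|Z\|_2^2/2)+o(1)$.
\end{proposition}

\begin{proof}
We may replace $g$ by the function $h$ of Lemma \ref{approx}, which still satisfies the conclusions of Lemmas \ref{atoms} and \ref{nogauss}. By the method of moments it is enough to prove Wick's formula, up to $o(1)$, for any translates $h_1,\dots,h_k$ of $h$. We have $\E\prod_ih_i=\sum_Ow(O)$. Here $O$ runs over the boundedly many $\mathrm{GL}_n$-orbits of $k$-tuples of matrices of rank $r$ with sum zero, and
\[w(O)=\sum_{(Q_i)\in O}\prod_i\hat h_i(Q_i).\]
The \emph{dimension} of a tuple is $\dim\sum_i\col Q_i$. For $I\subset[k]$ let $Q_I=\sum_{i\in I}Q_i$.

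\medskip\noindent\textbf{Step 1.} We claim that $w(O)=o(1)$ unless
\begin{equation}\label{pure}
\rk Q_{I\cup\{j\}}-\rk Q_I=\pm r\quad\text{whenever }j\notin I.
\end{equation}

Take $\iota\in V^{rk}$ at random, and consider tuples of forms modulo their common radical. With positive probability $(\iota^TQ_i\iota)_i$ is isomorphic to $(Q_i)_i$, and otherwise it has smaller dimension. The transition probabilities between isomorphism classes of tuples of rank at most $r$ thus form an invertible triangular matrix, which does not depend on $n$. Moreover $1[\iota^TQ\iota=A]=\E_s\chi_Q(\iota s\iota^T)\overline{\chi_A(s)}$. It follows that $1_O$ is a linear combination of functions $\prod_i\chi_{Q_i}(s_i)$, with coefficients of bounded total size.

Suppose that \eqref{pure} fails. Order the indices so that $I$ comes first and $j$ next, and let $r_1,\dots,r_k$ be the ranks of the partial sums for tuples in $O$. Insert the indicator of these ranks into $w(O)$ and then expand $1_O$. We obtain a bounded combination of expressions
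\[\langle\Pi_{r_k}M_k\Pi_{r_{k-1}}\cdots\Pi_{r_1}M_11,1\rangle,\]
where $\Pi_j$ is projection to level $j$ and $M_i$ is multiplication by a translate of $h$. Translations commute with the $\Pi_j$. So by Lemma \ref{operator} each $\Pi_{r_i}M_i\Pi_{r_{i-1}}$ has bounded norm, and one of them has norm $o(1)$. This proves the claim.

\medskip\noindent\textbf{Step 2.} Assume \eqref{pure}. When the rank goes up by $r$, the column spaces add directly. When it goes down by $r$, we have $\col Q_j\subset\col Q_I$. Take a maximal $I$ with $\rk Q_I=r|I|$, let $J$ be its complement, and take a maximal $I'\subset J$ with the same property. All the column spaces lie in $\col Q_I$. Those indexed by $J$ lie in $\col Q_{I'}$, and $Q_J=-Q_I$. So $\col Q_{I'}=\col Q_I$.

Write $Q_i=l_iB_il_i^T$ and $a_i(l)=\hat h_i(lB_il^T)$. Then $l_J=l_IA$ for some block matrix $A$, and $w(O)$ is a constant multiple of
\begin{equation}\label{form}
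\sum_{l_I}\prod_{i\in I}a_i(l_i)\prod_{j\in J}a_j((l_IA)_j),
\end{equation}
where the sum is over $l_I$ with independent columns. The map $l_I\mapsto l_{I'}$ is bijective. If $I'\ne J$, then the Cauchy--Schwarz inequality bounds the sum by $O(\|\hat h\|_\infty)=o(1)$.

So every orbit of dimension other than $rk/2$ is negligible. In the remaining case $I'=J$, we may drop the independence condition from \eqref{form}, since this adds only a bounded combination of the $w(O')$ for orbits of smaller dimension.

\medskip\noindent\textbf{Step 3.} Now $A$ is invertible. Applying \eqref{pure} to $I\setminus\{i\}$ and $j$ shows that each block $A_{ij}$ is zero or invertible. Also $AB_JA^T=-B_I$, where $B_I$ and $B_J$ are block diagonal. So $(A^{-1})_{ji}$ is invertible whenever $A_{ij}$ is.

Suppose that for some $j$ two blocks $A_{ij}$ and $A_{i'j}$ are non-zero. Regard $\Psi(l_J)=\prod_{s\in I}a_s((l_JA^{-1})_s)$ as a matrix with rows indexed by $l_j$. Then \eqref{form} is $O(\|\Psi\|_{\rm op})=O(\|\Psi\Psi^*\|_{HS}^{1/2})$. By \eqref{HS} and the Cauchy--Schwarz inequality,
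\[\|\Psi\Psi^*\|_{HS}^2=p^{-rn}\sum_{u,\xi\in V^r}\prod_{s\in I}\Delta_{a_s}\big(u(A^{-1})_{js},\,\xi A_{sj}^T\big)=O\big(\Theta(a_i)^{1/2}\Theta(a_{i'})^{1/2}\big).\]
Translating $h$ multiplies its coefficient function by a quadratic phase, so this is $o(1)$ by Lemma \ref{nogauss}.

In the orbits that remain, the indices are matched in pairs with $Q_j=-Q_i$, and different pairs have independent column spaces. For a given matching, these orbits contribute $\prod\E h_ih_j$ up to orbits of smaller dimension. This is Wick's formula.
\end{proof}

\section{Proofs of the main theorems}\label{s6}

\subsection{The Gaussian case}

\begin{proposition}\label{inert}
Assume $\bT(r-1)$. If $f:S_n\to[-1,1]$ is inert, then $\|f^{=r}\|_2=o(1)$.
\end{proposition}

\begin{proof}
Suppose not, and let $g=f^{=r}$. The matrices of rank $r$ form two congruence classes, and the corresponding parts of $g$ are $(g\pm\zeta^{-r}Pg)/2$. Let $g_0$ be one of these parts with $\sigma=\lim\|g_0\|_2>0$. By \eqref{perp}, it suffices to show that $g_0$ is tileable.

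Random sampling approximates $Pg$ in $L^2$ by averages of boundedly many translates of $g$. So Proposition \ref{clt} extends to combinations of the real and imaginary parts of translates of $g_0$. If the congruence class is closed under negation, then $g_0$ is real. Otherwise $\E_xg_0(x+s)g_0(x+s')=0$ for all $s,s'$, and the Gaussian vectors below are circularly symmetric complex ones.

For $Q$ in the class, $\kappa(s)=\E_\iota\chi_Q(\iota s\iota^T)$ does not depend on $Q$. By Lemma \ref{atoms}, two frequencies chosen independently with weights $|\hat g_0|^2$ have independent column spaces with probability $1-o(1)$. Their restrictions to a random $\iota$ are then independent. So the covariances over $x$ of the vector $(g_0(x+\iota s\iota^T))_{s\in S_m}$ converge in probability over $\iota$. The vector therefore converges in distribution to a centred Gaussian vector $\xi$ with $\E\xi_s\overline{\xi_{s'}}=\sigma^2\kappa(s-s')$.

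For two independent $\iota,\iota'$ and the same $x$, the same argument gives a Gaussian pair $(\xi,\xi')$ with $\xi_0=\xi_0'$ and $\E\xi_s\overline{\xi'_{s'}}=\sigma^2\kappa(s)\overline{\kappa(s')}$. Thus $\xi$ and $\xi'$ are conditionally independent given $\xi_0$. Let $\lambda$ be a bounded continuous function of $\xi$, and write $\E[\lambda(\xi)\mid\xi_0]=\varphi(\xi_0)$ with $\varphi$ bounded and continuous. Expanding the square gives
\begin{equation}\label{gaussmarg}
\E_x\Big|\E_\iota\lambda\big((g_0(x+\iota s\iota^T))_s\big)-\varphi(g_0(x))\Big|^2=o(1).
\end{equation}

The average $\xi_*=\E_s\xi_s$ has variance $\sigma^2\omega$, where $\omega=\P[\iota^TQ\iota=0]\ge p^{-rm}$. By stationarity it is independent of the vector $\xi-\xi_*$. For a small $\beta>0$ choose $\alpha>0$ with $\alpha^2\omega+\beta^2(1-\omega)=1$, and let
\[\tilde\xi_s=\alpha\xi_*+\beta(\xi_s-\xi_*).\]
With high probability $\tilde\xi$ is almost constant. Its law has a density $\lambda_0$ with respect to the law of $\xi$, and $\lambda_0$ is invariant under translations of $S_m$. Since $\tilde\xi_0$ and $\xi_0$ have the same law, $\E[\lambda_0(\xi)\mid\xi_0]=1$.

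Approximate $\lambda_0$ in $L^1$ by a non-negative, bounded, continuous and translation-invariant function $\lambda$, and use it as a weight. By \eqref{gaussmarg} the resulting tiling has arbitrarily small error, and $g_0$ is almost constant on most of its tiles.
\end{proof}

\subsection{Completing the induction}

\begin{proposition}\label{allr}
The statement $\bT(r)$ holds for every $r$.
\end{proposition}

\begin{proof}
Assume $\bT(r-1)$, and let $g$ have level at most $r$ and $\|g\|_2\le1$. By treating real and imaginary parts in turn we may assume that $g$ is real. Fix $\d>0$ and $L>1$. Choose a polynomial $\pi$ with $\pi(p^{-j})=1$ for $0\le j\le r$ and $|\pi(p^{-j})|\le\d$ for $j>r$. Let $C_\pi$ be the sum of the moduli of its coefficients. Let $f$ be $g$ truncated to $[-K,K]$, and apply Lemma \ref{exhaust} to $f/K$.

By Proposition \ref{inert}, with probability $1-o(1)$ we have $\|f_T^{=j}\|_2=o(1)$ for $1\le j\le r$. By \eqref{markov}, with probability $1-L^{-2}-o(1)$ we also have $\|g_T\|_2\le L$, and hence $\|g_T-f_T\|_1\le L^2/K$. Since $g_T=\pi(R)g_T$, where $R$ now acts on the tile, such tiles satisfy
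\[\|g_T-\E f_T\|_1\le\d L+C_\pi L^2/K+o(1).\]
Choose $L$, then $\d$, then $K$, to make both this bound and the exceptional probability as small as we please. Splitting into tiles of dimension $m$ and using Markov's inequality shows that $g$ is tileable.
\end{proof}

It remains to make the tiles disjoint.

\begin{lemma}\label{round}
Take a sequence of $M$-tilings with $M\to\infty$ and error $o(1)$, and pick a uniformly random tile $T'$ of dimension $m$ inside the random tile. If $T'$ has some property with probability at least $1-\d$, then disjoint tiles with that property cover a proportion at least $1-\d-o(1)$ of $S_n$.
\end{lemma}

\begin{proof}
Give each tile the weight $\P[T']|S_n|/|S_m|$. The total weight $h(x)$ through $x$ satisfies $\|h-1\|_1\le\gamma^2$ for some $\gamma=o(1)$. The weight through distinct points $x,x'$ is $O_m(p^{-M})h(x)$, because the direction of $T'$ must contain $\col(x-x')$. Discard the tiles without the property. Discard also those that contain a point with $h>1+\gamma$, which have probability $O_m(\gamma)$. Divide the weights by $1+\gamma$ and apply Theorem \ref{Kahn}.
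\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{tiling}]
It suffices to treat sequences. For Theorem \ref{tiling}, Proposition \ref{allr} gives tilings with $M\to\infty$ and error $o(1)$ such that $g$ varies by $o(1)$ on $T$ with probability $1-o(1)$. Apply Lemma \ref{round}.

For Theorem \ref{main}, take the tilings of Lemma \ref{exhaust} for $f$. By Propositions \ref{inert} and \ref{allr} and by \eqref{unif}, every inert sequence is $o(1)$-uniform. So $f_T$ is $o(1)$-uniform with probability $1-o(1)$. The quantity in \eqref{unif} equals $\langle Rf,f\rangle-(\E f)^2$. When we pass to a random $m$-dimensional tile $T'\subset T$, the mean of the first term changes by $O(p^{-m})$, since two random vectors in $\F_p^m$ are dependent with that probability. The mean of $(\E f)^2$ does not decrease. Hence $f_{T'}$ is $\e$-uniform with probability $1-O(\e^{-2}p^{-m})-o(1)$, and Lemma \ref{round} completes the proof.
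\end{proof}

\begin{proof}[Proof of Corollary \ref{increment}]
For $r$ large in terms of $\eta$, the function $g=f^{=1}+\dots+f^{=r}$ satisfies $\|g\|_2^2\ge2\eta^2$, by \eqref{unif} and the fact that $p\ge3$. Apply Theorem \ref{tiling} to $g$ with a small $\e$. Let $Z$ equal $\E f_T-\E f$ on each tile $T$, and $0$ elsewhere. Then
\[\|g\|_2^2=\langle f-\E f,g\rangle=\langle Z,g\rangle+O(\e^{1/2}),\]
so $\E Z^2\ge3\eta^2/2$ if $\e$ is small enough. Since $|Z|\le2$ and $|\E Z|\le2\e$, we also have $\E Z^2\le4\E\max(Z,0)+4\e$. Hence $Z\ge\eta^2/4$ on some tile.
\end{proof}

\section{Open problems}

We used the assumption that $p$ is odd in Lemma \ref{operator}, to rule out terms that are quadratic in $\tau$. When $p=2$ squaring is additive, so such terms occur. They lead to conditions $xl+\operatorname{diag}(x)=y$, which do not hold on the whole of any large tile.

\begin{conjecture}
Theorem \ref{main} holds for $p=2$, with uniformity defined by the inequality $\|Pf-\E f\|_2\le\e$.
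\end{conjecture}

For higher degrees, bias--rank theorems identify the relevant frequencies. However, a frequency of bounded rank can now split into two parts in unboundedly many ways, as in $lq+l'q'=l(q+l'l'')+l'(q'-ll'')$. So even the easy half of Lemma \ref{operator} needs a new argument.

\begin{conjecture}
For $p>d$, Theorem \ref{main} holds for symmetric tensors of order $d$ and the differences $w^{\otimes d}$.
\end{conjecture}

Our notion of uniformity does not control triples $x,x+ww^T,x+2ww^T$. If $F$ is any linear combination of minors of $x$, of any sizes, then $F(x+tww^T)$ is an affine function of $t$. So $e(F)$ is an obstruction for triples, although $F$ may have degree $n$.

\begin{question}
Does every dense subset of $S_n$ contain a tile of dimension $m$ once $n$ is large enough?
\end{question}

Finally, the dimension $m_0$ in Theorem \ref{main} is $O(\log\e^{-1})$, but our argument gives no explicit bound for $n$, and we would like to have one.

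\end{document}
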